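# Rapid mixing for colorings: $(1+o(1))\Delta$ colors on triangle-free graphs and $7\Delta/6$ colors on all graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Glauber dynamics for proper $q$-colorings mixes in polynomial time on every triangle-free graph of maximum degree $\Delta$ when $q\ge\Delta+C\Delta^{15/16}$, where $C$ is an absolute constant. For approximate counting, the leading constant $1$ is optimal unless NP = RP. On arbitrary graphs with $\Delta$ large, we prove rapid mixing for $q\ge 7\Delta/6$. For both classes, the best previous threshold was $(1+1/e+o(1))\Delta\approx1.368\Delta$.

## 1. Introduction

Let $G$ be a graph on a set $V$ of $n$ vertices, with maximum degree at most $\Delta$. A step of the Glauber dynamics picks a uniformly random vertex and gives it a uniformly random color not used by its neighbors.

### Previous results

Chen, Galanis, Štefankovič and Vigoda [CGŠV] proved mixing time $n^{c(\alpha)}$ on triangle-free graphs when $q\ge\alpha\Delta+1$ and $\alpha>\alpha^*\approx1.763$. Feng, Guo, Yin and Zhang [FGYZ] reached the same threshold independently. The running time was later improved [CLV, CF].

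On general graphs, the threshold for $q/\Delta$ fell from $2$ [Je] to $11/6$ [Vi], $11/6-\varepsilon$ [CDMPP], $1.809$ [CV] and $1.7408$ [LO]. Most recently, Yang [Ya] proved a spectral gap $\Omega_\delta(1/n)$ for $q\ge(1+1/e+\delta)\Delta$ and large $\Delta$. To our knowledge, this is the best threshold known even for triangle-free graphs.

The range $q\ge(1+\delta)\Delta$, with $\Delta$ large, was reached at girth at least $7$ by Jain, Mizgerd and Vigoda [JMV]. Chen and Liu [CL] reached it at girth at least $5$, and they identify 4-cycles as the obstacle to treating triangle-free graphs. If the girth is large in terms of $\Delta$, then $q\ge\Delta+3$ suffices [CLMM].

### New results

**Theorem 1 (triangle-free graphs).** There is an absolute constant $C$ such that the following holds for all $\Delta\ge1$. If $G$ is triangle-free and $q\ge\Delta+C\Delta^{15/16}$, then the Glauber dynamics has spectral gap at least
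$$\frac1{2n}\Big(\frac{q-\Delta}{2q}\Big)^{2e}.$$
Its mixing time is $O(\Delta^{0.34}n^2\log q)$. If also $q\ge(1+\delta)\Delta$, the mixing time is $O_\delta(n^2\log q)$.

By the standard reduction [Je], this gives an FPRAS for the number of colorings. For even $q$ with $4\le q<\Delta$, there is no FPRAS on triangle-free graphs unless NP = RP [GŠV]. So the threshold in Theorem 1 is asymptotically optimal.

**Theorem 2 (all graphs).** There are absolute constants $\Delta_0,\kappa>0$ such that, for every $G$, if $\Delta\ge\Delta_0$ and $q\ge7\Delta/6$, then the spectral gap is at least $\kappa/n$. The mixing time is $O(n^2\log q)$.

**Theorem 3 (lists and optimal mixing).** For each $\delta\in(0,1]$ there are $\Delta_0(\delta),\kappa(\delta)>0$ with the following property. Let $\Delta\ge\Delta_0(\delta)$, and suppose that $G$ is triangle-free or that $\delta\ge1/6$.

1. For any lists with $|L(v)|\ge\deg(v)+\delta\Delta$, the Glauber dynamics on list-colorings has spectral gap at least $\kappa(\delta)/n$.
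2. For $q\ge(1+\delta)\Delta$, the uniform distribution on $q$-colorings is $1/\kappa(\delta)$-spectrally independent, and the mixing time is $O_{\delta,\Delta,q}(n\log n)$.

The constants $C$ and $\Delta_0$ are large and we do not optimize them. We claim no improvement for small $\Delta$.

### Method and credit

We use the Bochner method [BCDP], recently applied to colorings in [CL, LO, Ya]. We take the single-color projections from Li and Oveis Gharan [LO]. We take from Yang [Ya] the representation of a color class as a hard-core model with activities $1/(a_v-1)$, where $a_v$ is the number of colors available at $v$. Yang's threshold comes from combining the worst-case bound $a_v\ge q-\Delta$ with the tree uniqueness threshold, which is about $e/\Delta$.

We add three ingredients.

* **A hard-core criterion that gains from triangles** (Section 2). The degree of $v$ is replaced by the spectral radius $\rho_v$ of the *complement* of the graph induced on its neighborhood.
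* **A transfer principle that tolerates bad vertices** (Section 3). The bound $a_v>\rho_v/e$ is needed only in a suitable "typical" sense.
* **Local uniformity as a functional inequality** (Sections 4 and 5). This supplies that bound, first for triangle-free graphs and then for all graphs.

We write $N(v)$ for the neighborhood of $v$, $N[v]=N(v)\cup\{v\}$, and $S\pm v$ for adding or removing an element. Constants in $O(\cdot)$ are absolute unless subscripted.

## 2. A Poincaré inequality for the hard-core model

Given activities $\lambda_v>0$ and $S\subseteq V$, the hard-core measure $\nu_S$ gives each independent set $I\subseteq S$ probability $\prod_{v\in I}\lambda_v/Z(S)$. A vertex $v\in S$ is *free* for $I$ if $N[v]\cap I=\emptyset$. For such $v$, put $\nabla_vF(I)=F(I+v)-F(I)$. We say that $\nu_S$ satisfies $\mathrm{PI}(\gamma)$ if, for all $F$,
$$\gamma\operatorname{Var}_{\nu_S}F\le \mathbb E_{\nu_S}\sum_{v\text{ free}}\lambda_v(\nabla_vF)^2 .$$

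Let $\mathbf B_v$ be the $0/1$ matrix indexed by $N(v)$ whose $(u,w)$ entry is $1$ exactly when $u,w$ are distinct and nonadjacent. Let $\rho_v$ be its operator norm, with $\rho_v=0$ for isolated $v$. Note that $\rho_v\le\deg(v)$.

**Theorem 4.** Let $0<r<1$. Suppose that $\lambda_v\le\Lambda/\Delta$ and $\lambda_v\rho_v\le er^2$ for all $v$. Then every $\nu_S$ satisfies $\mathrm{PI}(\gamma)$ with $\gamma=(1-r)^{2\Lambda/r^2}$.

We first bound covariances. The argument modifies Weitz's recursion [We] so that it never follows two sides of a triangle in succession. It uses the square-root potential, as in [MP]. See [Ef] for other spectral-radius conditions.

**Lemma 5.** Under the hypotheses of Theorem 4, let $p_v=\nu_S(v\in I)$. For every $\varphi\in\mathbb R^S$,
$$\operatorname{Var}_{\nu_S}\Big(\sum_{v\in I}\varphi_v\Big)\le\Big(1+\frac{\Lambda}{1-r}\Big)\sum_{v\in S}p_v\varphi_v^2 .$$

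*Proof.* Extend $\varphi$ by zero to $V$. For any $S\subseteq V$, let $\bar\varphi(S)=\mathbb E_{\nu_S}\sum_{u\in I}\varphi_u$. For $v\in S$, define
$$m(S,v)=\varphi_v+\bar\varphi(S\setminus N[v])-\bar\varphi(S-v),\qquad R(S,v)=\lambda_v\frac{Z(S\setminus N[v])}{Z(S-v)}.$$
For each ordered edge $(v,u)$, define
$$Q_{vu}=\max\{R(S,u)\,m(S,u)^2:\ u\in S\subseteq V,\ \ S\cap N(u)\cap N[v]=\emptyset\}.$$

Fix $v$ and $W\subseteq V\setminus N[v]$. For $T\subseteq N(v)$, put $x(T)=\log(Z(W\cup T)/Z(W))$ and $Q(T)=\sum_{u\in T}Q_{vu}$. Both are nonnegative and increasing in $T$. We claim that
$$|\bar\varphi(W\cup T)-\bar\varphi(W)|\le\sqrt{x(T)Q(T)}.\tag{1}$$

We use induction on $|T|$, the empty case being trivial. Pick $u\in T$, and set
$$T'=T-u,\qquad T''=T\setminus N[u],\qquad S'=W\cup T''\cup\{u\},\qquad p=\nu_{W\cup T}(u\in I).$$
Since $(W\cup T)\setminus N[u]=S'\setminus N[u]$, conditioning on whether $u\in I$ gives
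$$\bar\varphi(W\cup T)=(1-p)\,\bar\varphi(W\cup T')+p\,\bar\varphi(W\cup T'')+p\,m(S',u).$$
We have $p=\lambda_uZ(S'\setminus N[u])/Z(W\cup T)\le R(S',u)$, and $S'$ is one of the sets in the definition of $Q_{vu}$. Hence $p|m(S',u)|\le\sqrt{pQ_{vu}}$. By induction, $T''\subseteq T'$ and Cauchy–Schwarz, the left side of (1) is at most
$$\sqrt{x(T')Q(T')}+\sqrt{pQ_{vu}}\le\sqrt{(x(T')+p)\,Q(T)}.$$
Finally, $x(T)=x(T')-\log(1-p)\ge x(T')+p$. This proves (1).

For $v\in S$, apply (1) with $W=S\setminus N[v]$ and $T=S\cap N(v)$. With $x=x(T)\le\sum_{u\in T}\lambda_u\le\Lambda$, we get
$$|m(S,v)|\le|\varphi_v|+\Big(x\sum_{u\in S\cap N(v)}Q_{vu}\Big)^{1/2},\qquad R(S,v)=\lambda_ve^{-x}.\tag{2}$$
Use (2) at the vertex $u$, for the set attaining $Q_{vu}$. Since $xe^{-x}\le1/e$,
$$\sqrt{Q_{vu}}\le\sqrt{\lambda_u}\,|\varphi_u|+\Big(\frac{\lambda_u}{e}\sum_{w\in N(u)}\mathbf B_u(v,w)\,Q_{uw}\Big)^{1/2}.$$

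Take $\ell^4$ norms over ordered edges, and write $\mathcal Q=(\sum Q_{vu}^2)^{1/4}$. Each matrix $\lambda_u\mathbf B_u/e$ has operator norm at most $r^2$, so
$$\mathcal Q\le\Lambda^{1/2}\Delta^{-1/4}\|\varphi\|_4+r\mathcal Q.$$
Substituting in (2), and using $(\sum_uQ_{vu})^2\le\Delta\sum_uQ_{vu}^2$, gives
$$\|m(S,\cdot)\|_4\le\|\varphi\|_4+\Lambda^{1/2}\Delta^{1/4}\mathcal Q\le\Big(1+\frac\Lambda{1-r}\Big)\|\varphi\|_4 .$$

Let $\Sigma$ be the covariance matrix of the indicators $\mathbf 1_{v\in I}$ under $\nu_S$, and let $D=\operatorname{diag}(p_v(1-p_v))$. Then $m(S,\cdot)=D^{-1}\Sigma\varphi$. So every eigenvalue of $D^{-1}\Sigma$ is at most $1+\Lambda/(1-r)$. The same holds for the similar symmetric matrix $D^{-1/2}\Sigma D^{-1/2}$, and the lemma follows. ∎

*Proof of Theorem 4.* We use the localization behind the field dynamics [CFYZ, CE]. Sample $I\sim\nu_S$ and give the vertices independent uniform labels in $[0,1]$. Let $J_t$ be the set of elements of $I$ with label above $t$. Given $J_t$, the set $I\setminus J_t$ is hard-core with activities $t\lambda_v$ on the vertices free for $J_t$. Let $p_v$ denote its marginals.

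Put $\mathcal V(t)=\mathbb E\operatorname{Var}(F(I)\mid J_t)$, a smooth function of $t$. Then $\mathcal V(1)=\operatorname{Var}F$, and
$$\lim_{t\downarrow0}\frac{\mathcal V(t)}t=\mathbb E\sum_{v\text{ free}}\lambda_v(\nabla_vF)^2.$$

The set $J_t$ is an independent thinning of $J_{t-h}$. So $M_t=\mathbb E[F\mid J_t]$ is a martingale as $t$ decreases, and $\mathcal V(t)-\mathcal V(t-h)=\mathbb E(M_{t-h}-M_t)^2$. Given $J_t$, there are three cases:

* With probability $p_vh/t+O(h^2)$, exactly the free vertex $v$ is added. The increment is then $\operatorname{Cov}(F,\mathbf 1_{v\in I}\mid J_t)/p_v+O(h)$.
* No vertex is added, and the increment is $O(h)$.
* With probability $O(h^2)$, several vertices are added.

Here the implied constants may depend on everything except $h$. Hence
$$t\,\mathcal V'(t)=\mathbb E\,\mathcal S,\qquad \mathcal S:=\sum_{v\text{ free for }J_t}\frac{\operatorname{Cov}(F,\mathbf 1_{v\in I}\mid J_t)^2}{p_v}.$$

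With $\varphi_v=\operatorname{Cov}(F,\mathbf 1_{v\in I}\mid J_t)/p_v$, we have $\mathcal S=\operatorname{Cov}(F,\sum_v\varphi_v\mathbf 1_{v\in I}\mid J_t)=\sum_vp_v\varphi_v^2$. Cauchy–Schwarz and Lemma 5, with parameters $t\Lambda$ and $r\sqrt t$, give
$$\mathcal S\le\Big(1+\frac{t\Lambda}{1-r\sqrt t}\Big)\operatorname{Var}(F\mid J_t).$$
Therefore $(\mathcal V/t)'\le\frac{\Lambda}{1-r\sqrt t}\,(\mathcal V/t)$. Grönwall's inequality finishes the proof, because
$$\int_0^1\frac{dt}{1-r\sqrt t}=\frac2{r^2}\int_0^r\frac{y\,dy}{1-y}\le\frac2{r^2}\log\frac1{1-r}.\qquad∎$$

## 3. From hard-core models to colorings

Fix a real number $s\ge4$ and finite lists with $|L(v)|\ge\deg(v)+s$. Put $K=\max(1,\Delta/s)$. Let $\Omega$ be the set of proper list-colorings. Unless stated otherwise, expectations, norms and inner products refer to the uniform measure on $\Omega$.

For $\sigma\in\Omega$, define
$$A_v=L(v)\setminus\sigma(N(v)),\qquad a_v=|A_v|\ge s,\qquad A_v^*=A_v\setminus\{\sigma_v\},\qquad\lambda_v=\frac1{a_v-1}.$$
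For $c\in A_v$, let $\sigma^{v,c}$ be $\sigma$ with $v$ recolored $c$.

Let $P_v$ be conditional expectation given the colors off $v$, and let $D_v=\mathrm{Id}-P_v$. Both are orthogonal projections. The Glauber dynamics is the positive semidefinite operator $\mathrm{Id}-\mathcal L/n$, where $\mathcal L=\sum_vD_v$. It is irreducible since $s\ge2$. If $\zeta$ is the least positive eigenvalue of $\mathcal L$, then the spectral gap is $\zeta/n$ and the mixing time is $O(n\zeta^{-1}\log(4|\Omega|))$.

For a function $g$ on $\Omega$, write
$$\mathcal N_v(g)=\|g\|^2+\sum_{u\in N(v)}\|D_ug\|^2 .$$

**Proposition 6.** Suppose that thresholds $b_v>1$ and numbers $\gamma\in(0,1]$, $\beta\ge0$ satisfy the following two conditions.

* **(H)** Every hard-core measure on an induced subgraph of $G$, with activity at most $1/(b_v-1)$ at each $v$, satisfies $\mathrm{PI}(\gamma)$.
* **(U)** For every vertex $v$ and every function $g$, we have $\mathbb E[\mathbf 1_{a_v<b_v}\,g^2]\le\beta\,\mathcal N_v(g)$.

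Then $\zeta\ge\gamma-O(K/s+K^{3/2}\beta^{1/2})$.

### 3.1. Two-site estimates

Given a function $f$, put $g_v=D_vf$, and put $H_{uv}=\|D_ug_v\|^2$ for $u\ne v$. The single-color projections of [LO] are
$$h_{v,c}(\sigma)=\begin{cases}g_v(\sigma)&\text{if }\sigma_v=c,\\-\lambda_v(\sigma)\,g_v(\sigma^{v,c})&\text{if }c\in A_v^*(\sigma),\\0&\text{otherwise.}\end{cases}$$
If an event $\mathcal A$ is determined by the colors off $v$, then averaging over $\sigma_v$ gives
$$\mathbb E\Big[\mathbf 1_{\mathcal A}\sum_{c\in A_v^*}\lambda_v\,g_v(\sigma^{v,c})^2\Big]=\|\mathbf 1_{\mathcal A}g_v\|^2.\tag{3}$$
In particular, $\sum_c\|h_{v,c}\|^2\le(1+\frac1{s-1})\|g_v\|^2$.

Estimates close to the next lemma appear in [LO, Ya]. We need to keep the terms $H_{uv}$ for adjacent pairs, so we give a full proof.

**Lemma 7.** Let $u\ne v$.

(a) If $u,v$ are nonadjacent, then $\langle g_u,g_v\rangle=H_{uv}$. For any event $\mathcal A$ determined by the colors off $\{u,v\}$,
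$$\sum_c\mathbb E[\mathbf 1_{\mathcal A}h_{u,c}h_{v,c}]\le(1+O(1/s))H_{uv}.$$

(b) If $u,v$ are adjacent and $\mathcal A$ is determined by the colors off $u$, then
$$\sum_c\mathbb E[\mathbf 1_{\mathcal A}|h_{u,c}h_{v,c}|]\le\frac{\|\mathbf 1_{\mathcal A}g_u\|\,\|g_v\|}{s-1}.$$

(c) If $u,v$ are adjacent and $X_{uv}=\sum_c\langle h_{u,c},h_{v,c}\rangle$, then
$$\langle g_u,g_v\rangle=X_{uv}+\tfrac12(H_{uv}+H_{vu})+O(s^{-2})(\|g_u\|^2+\|g_v\|^2).$$

*Proof.* (a) The projections $D_u,D_v$ commute, which gives the first claim. Condition on the colors off $\{u,v\}$. Then $(i,j)=(\sigma_u,\sigma_v)$ is uniform on $A_u\times A_v$. For $c\in A_u$ and any function $\psi$ of $i$,
$$\mathbb E[(\mathbf 1_{i=c}-\lambda_u\mathbf 1_{i\ne c})\psi(i)]=\lambda_u(\psi(c)-\mathbb E\psi).$$
Applying this in each coordinate shows that $\sum_ch_{u,c}h_{v,c}$ has conditional expectation
$$\lambda_u\lambda_v\sum_{c\in A_u\cap A_v}(D_uD_vf)(c,c)^2 .$$
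This lies between $0$ and $(\frac s{s-1})^2$ times the conditional expectation of $(D_uD_vf)^2$.

(b) Only colors $c\in A_u^*\cap A_v^*$ contribute. Use $\lambda_u\lambda_v\le\sqrt{\lambda_u\lambda_v}/(s-1)$, Cauchy–Schwarz and (3).

(c) It suffices to work conditionally on the colors off $\{u,v\}$. We may assume that $f$ has conditional mean zero. Write $\epsilon=s^{-2}(\|g_u\|^2+\|g_v\|^2)$.

Let $U,W$ be the sets of colors available to $u,v$ when the edge $uv$ is ignored. Put $m=|U|-1$ and $m'=|W|-1$, so that $m,m'\ge s$. The pair $(i,j)=(\sigma_u,\sigma_v)$ is uniform on the $N_0$ pairs in $U\times W$ with $i\neq j$.

Let $\phi(i)$ and $\psi(j)$ have mean zero, and let $|\cdot|$ denote the unweighted Euclidean norm. The mean-zero condition says that $(m'+1)\sum_U\phi=\sum_{U\cap W}\phi$, so $|\sum_U\phi|\le|\phi|/\sqrt s$. Also $\|\phi\|^2\ge s|\phi|^2/N_0$. The same bounds hold for $\psi$. Since
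$$N_0\langle\phi,\psi\rangle=\sum_U\phi\sum_W\psi-\sum_{c\in U\cap W}\phi(c)\psi(c),$$
we obtain
$$\langle\phi,\psi\rangle=-\frac1{N_0}\sum_{c\in U\cap W}\phi(c)\psi(c)+O(s^{-2})\|\phi\|\|\psi\|,\qquad|\langle\phi,\psi\rangle|\le\frac2s\|\phi\|\|\psi\|.\tag{4}$$

The second bound gives $\|P_uP_vf\|\le\frac2s\|P_vf\|$, and likewise with $u,v$ exchanged. Since $s\ge4$, it also gives
$$\|P_uf\|^2+\|P_vf\|^2\le2\|P_uf-P_vf\|^2=2\|g_u-g_v\|^2.$$
Thus $D_vg_u-D_ug_v=(P_vP_u-P_uP_v)f$ has squared norm $O(\epsilon)$. Expanding $P_vg_u=g_u-D_vg_u$ and $P_ug_v=g_v-D_ug_v$ now yields
$$\begin{aligned}\langle g_u,g_v\rangle&=\langle D_vg_u,D_ug_v\rangle-\langle P_vg_u,P_ug_v\rangle\\&=\tfrac12(H_{uv}+H_{vu})-\langle P_vg_u,P_ug_v\rangle+O(\epsilon).\end{aligned}$$

By the first part of (4),
$$-\langle P_vg_u,P_ug_v\rangle=\frac1{N_0}\sum_{c\in U\cap W}\ \sum_{i\in U-c,\ j\in W-c}\frac{g_u(c,j)\,g_v(i,c)}{mm'}+O(\epsilon).$$
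The quantity $X_{uv}$ is the same sum with the kernel $1/(mm')$ replaced by
$$\frac{\mathbf 1_{i\ne j}}{(m-\mathbf 1_{j\in U})(m'-\mathbf 1_{i\in W})}.$$
The difference of the two kernels is $\mathbf 1_{i=j}/(mm')$ plus an $m\times m'$ matrix with entries $O(1/(smm'))$. Its operator norm is therefore $O(s^{-2})$. By Cauchy–Schwarz over $c$, the two sums differ by $O(s^{-2})\|g_u\|\|g_v\|=O(\epsilon)$. ∎

### 3.2. Proof of Proposition 6

We may assume that $\zeta\le1$ and $\beta\le1$. Choose $f$ with $\mathcal Lf=\zeta f$, normalized so that $\sum_v\|g_v\|^2=\langle f,\mathcal Lf\rangle=1$. Then $\|\sum_vg_v\|^2=\zeta$.

Sums over pairs below are over ordered pairs. Put $H=\sum_{u\ne v}H_{uv}$ and $X=\sum_{u\sim v}X_{uv}$. Lemma 7(a) and (c) give
$$\zeta=1+H+X+O(K/s).\tag{5}$$
Lemma 7(b) gives $|X|\le\Delta/(s-1)$, so $H=O(K)$.

Let $\chi_v=\mathbf 1_{a_v\ge b_v}$. Applying (U) to each $g_v$ gives
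$$\eta:=\sum_v\|(1-\chi_v)g_v\|^2\le\beta(1+H)=O(\beta K).\tag{6}$$
Define $Y_c=\sum_v\chi_vh_{v,c}$. We bound $\sum_c\|Y_c\|^2$ from both sides.

**Upper bound.** Expand the squares. The diagonal terms total at most $1+O(1/s)$. By Lemma 7(a), the nonadjacent pairs total at most $(1+O(1/s))H$.

For adjacent pairs, use $0\le1-\chi_u\chi_v\le(1-\chi_u)+(1-\chi_v)$ and Lemma 7(b). These pairs total at most
$$X+\frac2{s-1}\sum_{u\sim v}\|(1-\chi_u)g_u\|\,\|g_v\|\le X+O(K\sqrt\eta).$$
By (5),
$$\sum_c\|Y_c\|^2\le\zeta+O(K/s+K\sqrt\eta).\tag{7}$$

**The hidden hard-core model.** Fix a color $c$ and let $V_c=\{v:c\in L(v)\}$. Following [Ya], consider pairs $(\tau,J)$, where $\tau\in\Omega$ does not use $c$ and $J\subseteq V_c$ is independent. Give such a pair the weight $|\Omega|^{-1}\prod_{v\in J}\lambda_v(\tau)$. Let $\sigma$ be obtained from $\tau$ by recoloring $J$ with $c$.

If $v$ has no neighbor in $J$, then $A_v(\sigma)=A_v(\tau)$. Each $\sigma\in\Omega$ arises from exactly $\prod_{v:\sigma_v=c}(a_v(\sigma)-1)$ pairs. So the weights form a probability measure under which $\sigma$ is uniform.

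Condition on $\tau$ and on $J_0=\{v\in J:\chi_v(\tau)=0\}$. Then $I=J\setminus J_0$ has the hard-core law $\nu$ on
$$S=\{v\in V_c:\ \chi_v(\tau)=1,\ N(v)\cap J_0=\emptyset\},$$
with activities $\lambda_v=\lambda_v(\tau)\le1/(b_v-1)$. Write $\sigma_I$ for the resulting coloring. From the definitions:

* $v\in I$ if and only if $\sigma_I$ colors $v$ with $c$ and $\chi_v(\sigma_I)=1$;
* $v$ is free for $I$ if and only if $c\in A_v^*(\sigma_I)$ and $\chi_v(\sigma_I)=1$.

In both cases $\lambda_v(\sigma_I)=\lambda_v(\tau)$.

**Lower bound.** For families $\xi_v(I)$ defined when $v$ is free for $I$, put
$$\langle\xi,\xi'\rangle_*=\mathbb E_\nu\sum_{v\text{ free}}\lambda_v\xi_v(I)\xi'_v(I).$$
Take $\xi_v(I)=g_v(\sigma_{I+v})$. By the two equivalences above,
$$Y_c(\sigma_I)=\sum_{v\in I}\xi_v(I-v)-\sum_{v\text{ free}}\lambda_v\xi_v(I).$$
Since $\nu(I+v)=\lambda_v\nu(I)$ for free $v$, every function $F$ of $I$ satisfies $\mathbb E_\nu[Y_cF]=\langle\xi,\nabla F\rangle_*$. In particular $\mathbb E_\nu Y_c=0$. So (H) gives
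$$2\langle\xi,\nabla F\rangle_*\le\gamma^{-1}\mathbb E_\nu Y_c^2+\gamma\operatorname{Var}_\nu F\le\gamma^{-1}\mathbb E_\nu Y_c^2+\|\nabla F\|_*^2 .$$
Rearranging,
$$\mathbb E_\nu Y_c^2\ge\gamma\|\xi\|_*^2-\gamma\|\xi-\nabla F\|_*^2.\tag{8}$$

We choose the test function
$$F(I)=f(\sigma_I)+\sum_{v\in I}z_v,\qquad z_v=\mathbb E_\nu[g_v(\sigma_I)\mid v\text{ free}].$$
For free $v$, we have $f(\sigma_{I+v})-f(\sigma_I)=g_v(\sigma_{I+v})-g_v(\sigma_I)$. Hence $\xi_v(I)-\nabla_vF(I)=g_v(\sigma_I)-z_v$.

Given that $v$ is free, $I$ is hard-core on $S\setminus N[v]$. Applying (H) to this measure, and using $\lambda_v\le1/(s-1)$, gives
$$\begin{aligned}\gamma\|\xi-\nabla F\|_*^2&=\gamma\sum_{v\in S}\lambda_v\,\nu(v\text{ free})\operatorname{Var}_\nu(g_v(\sigma_I)\mid v\text{ free})\\&\le\frac1{s-1}\,\mathbb E_\nu\sum_{u\text{ free}}\lambda_u\sum_{v\ne u}\big(g_v(\sigma_{I+u})-g_v(\sigma_I)\big)^2.\end{aligned}$$

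Now average (8) over $(\tau,J_0)$ and sum over $c$. By (3), the terms $\|\xi\|_*^2$ total $\sum_v\|\chi_vg_v\|^2=1-\eta$. Every function $g$ satisfies
$$\mathbb E\sum_{c\in A_u^*}\lambda_u\big(g(\sigma^{u,c})-g(\sigma)\big)^2=2\,\mathbb E[\lambda_ua_u(D_ug)^2]\le4\|D_ug\|^2,$$
so the subtracted terms total at most $4H/(s-1)$. Therefore
$$\sum_c\|Y_c\|^2\ge\gamma(1-\eta)-O(K/s).$$
Together with (6) and (7), this proves the proposition. ∎

## 4. Local uniformity and triangle-free graphs

To verify (U), we use an exchangeable-pair argument in the spirit of Chatterjee [Ch]. Fix $v$. Call a function $M$ on $\Omega$ *$C_0$-admissible at $v$* if it can be written as
$$M=\sum_{u\in N(v)}D_u\psi_u,$$
where, for each $u\in N(v)$, recoloring $u$ changes each of $\psi_u$ and $M$ by at most $C_0$.

**Lemma 8.** If $M$ is $C_0$-admissible at $v$, then $\|Mg\|^2\le2C_0^2\Delta\,\mathcal N_v(g)$ for every $g$.

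*Proof.* Fix $u\in N(v)$, and let primes denote values after resampling the color of $u$. Then
$$\langle D_u\psi_u,Mg^2\rangle=\tfrac12\mathbb E[(\psi_u-\psi_u')(Mg^2-M'g'^2)].$$
We have $Mg^2-M'g'^2=(Mg+M'g')(g-g')+(M-M')gg'$ and $\mathbb E(g-g')^2=2\|D_ug\|^2$. Applying Cauchy–Schwarz and summing over $u\in N(v)$ gives
$$\begin{aligned}\|Mg\|^2&\le\sqrt2\,C_0\|Mg\|\sum_u\|D_ug\|+\tfrac12C_0^2\Delta\|g\|^2\\&\le\tfrac12\|Mg\|^2+C_0^2\Delta\sum_u\|D_ug\|^2+\tfrac12C_0^2\Delta\|g\|^2.\end{aligned}$$
Rearranging proves the lemma. ∎

The mean estimate in the next proof is the classical local uniformity calculation [DF].

**Lemma 9.** If $G$ is triangle-free and $s\ge20K$, then (U) holds with $b_v=1+|L(v)|/e$ and $\beta=32K/s$.

*Proof.* Let $N(v)=\{u_1,\dots,u_d\}$. Given the colors off $N(v)$, the colors of the $u_k$ are independent and uniform on the sets $A_{u_k}$. Let $\bar a$ be the conditional mean of $a_v$. Let $\psi_{u_k}$ be the conditional mean of $a_v$ when the colors of $u_1,\dots,u_k$ are also given. The martingale decomposition is
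$$M:=a_v-\bar a=\sum_kD_{u_k}\psi_{u_k}.$$
Recoloring one neighbor changes $a_v$ by at most $1$, so $M$ is $1$-admissible.

For $c\in L(v)$, put $x_c=\sum_{u\in N(v):\,c\in A_u}1/(a_u-1)$. Then $\sum_cx_c\le ds/(s-1)\le d+2K$. Using $1-1/a\ge e^{-1/(a-1)}$ and $e^{-x}\ge(2-x)/e$,
$$\bar a=\sum_{c\in L(v)}\ \prod_{u\in N(v):\,c\in A_u}\Big(1-\frac1{a_u}\Big)\ge\sum_{c\in L(v)}\frac{2-x_c}e\ge\frac{|L(v)|+s-2K}e\ge b_v+\frac s4 .$$
Thus $\mathbf 1_{a_v<b_v}\le16M^2/s^2$, and Lemma 8 applies. ∎

**Proof of Theorem 1.** Take $L(v)=\{1,\dots,q\}$ and $s=q-\Delta$. We may take $C\ge20$. Then $K\le\Delta^{1/16}$, so $s\ge CK^{15}$ and Lemma 9 applies.

The activities in (H) are at most $e/q$. Theorem 4, with $r^2=\Delta/q$ and $\Lambda=er^2$, gives (H) with
$$\gamma=(1-r)^{2e}\ge\Big(\frac s{2q}\Big)^{2e}\ge(4K)^{-2e}.$$
Proposition 6 yields
$$\zeta\ge\gamma-O(K^2/\sqrt s)\ge\gamma-O(C^{-1/2}K^{-11/2}).$$
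Since $2e<11/2$, we get $\zeta\ge\gamma/2$ when $C$ is a large enough absolute constant. The mixing bounds follow from $|\Omega|\le q^n$ and $2e/16<0.34$. ∎

**Proof of Theorem 3(1) for triangle-free graphs.** Take $s=\delta\Delta$, so that $K=1/\delta$. Lemma 9 applies for large $\Delta$. The activities in (H) are at most $e/(\deg(v)+\delta\Delta)$. Theorem 4, with $\Lambda=e/\delta$ and $r^2=1/(1+\delta)$, gives (H) with some $\gamma=\gamma(\delta)>0$. Proposition 6 gives $\zeta\ge\gamma-O_\delta(\Delta^{-1/2})\ge\gamma/2$ for large $\Delta$. ∎

## 5. General graphs

If $\rho_v$ is small, then Theorem 4 already tolerates the worst-case activity at $v$. If $\rho_v$ is large, we show that nonadjacent neighbors of $v$ repeat colors often enough to make $a_v$ large.

**Lemma 10.** Let $s=\Delta/6$, with $\Delta$ sufficiently large. For every graph $G$, condition (U) holds with $b_v=\max(s,\rho_v/2.7)$ and $\beta=O(1/\Delta)$.

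*Proof.* Fix $v$, and write $\rho=\rho_v$ and $\mathbf B=\mathbf B_v$. If $\rho\le2.7s$, then $a_v\ge b_v$ always. So assume
$$\rho=2.7xs,\qquad1<x\le20/9,$$
where the upper bound follows from $\rho\le6s$. Then $b_v=xs$.

Choose a nonnegative vector $y$ with $\mathbf By=\rho y$ and $\sum_uy_u=\rho$. Since $\rho y_u\le\sum_wy_w$, we have $0\le y_u\le1$. Throughout this proof, $u$ and $w$ range over $N(v)$.

**Step 1: two admissible functions.** Let $\phi_u$ indicate that $\sigma_u\in L(v)$ and that no other vertex of $N(v)$ has this color. When $\mathbf B(u,w)=1$, let $\phi_{uw}$ indicate that $\sigma_u=\sigma_w\in L(v)$ and that no third vertex of $N(v)$ has this color. Write $\sum'$ for a sum restricted to ordered pairs with $\mathbf B(u,w)=1$. Define
$$M_1=\sum_uy_u(\phi_u-P_u\phi_u),\qquad M_2=\sum_{u,w}{}'\,y_uy_w(\phi_{uw}-P_uP_w\phi_{uw}).$$
Then $M_1=\sum_uD_u(y_u\phi_u)$, and
$$M_2=\sum_wD_w\Big(\sum_u{}'\,y_uy_w\phi_{uw}\Big)+\sum_uD_u\Big(\sum_w{}'\,y_uy_wP_w\phi_{uw}\Big).$$
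The first inner sum lies in $[0,1]$. The second lies in $[0,6]$, because $P_w\phi_{uw}\le1/s$.

It remains to check that recoloring one vertex changes $M_1$ and $M_2$ by $O(1)$. Each color contributes at most $1$ to $\sum y_u\phi_u$ and at most $2$ to $\sum'y_uy_w\phi_{uw}$. Only two color classes change, so these sums change by $O(1)$.

Next, $P_u\phi_u=n_u/a_u$ and $P_uP_w\phi_{uw}=n_{uw}/(a_ua_w)$, where
$$n_u=|(A_u\cap L(v))\setminus\sigma(N(v)-u)|,\qquad n_{uw}=|(A_u\cap A_w\cap L(v))\setminus\sigma(N(v)\setminus\{u,w\})|.$$
Each of $a_u,n_u,n_{uw}$ changes by at most $1$. Also $n_u\le a_u$ and $n_{uw}\le\min(a_u,a_w)$. So the two ratios change by $O(1/s)$ and $O(1/s^2)$ respectively. There are at most $6s$ vertices and $36s^2$ pairs. Hence $M_1$ and $M_2$ are $O(1)$-admissible.

By Lemma 8, it now suffices to prove that every coloring with $a_v<xs$ satisfies
$$|M_1|+|M_2|\ge s/100.\tag{9}$$

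**Step 2: a second-moment inequality.** This step resembles Ginibre's inequality for repulsive gases [Gi]. Fix a coloring with $a_v<xs$, and put $\mathcal R=|M_1|+|M_2|+6$. Define
$$U=\{u:\phi_u=0\},\qquad t=\sum_{u\in U}y_u,\qquad z=\sum_{u\in U}y_u^2,\qquad k=2(x-1)s.$$
At most $\deg(v)-|U|/2$ colors of $L(v)$ appear on $N(v)$. So $a_v\ge s+|U|/2$, and
$$0\le t\le|U|\le k.\tag{10}$$

For $c\in A_v$, let $F_c=\sum_{u:\,c\in A_u}y_u/a_u$. Since $n_u\le|A_u\cap A_v|+1$,
$$\sum_{c\in A_v}F_c\ge\sum_uy_uP_u\phi_u-6\ge\rho-t-\mathcal R.$$
The left side is nonnegative and $0\le\rho-t\le\rho$. Hence $(\sum_cF_c)^2\ge(\rho-t)^2-2\rho\mathcal R$.

On the other hand,
$$\sum_{c\in A_v}F_c^2=\sum_{u,w}y_uy_w\frac{|A_u\cap A_w\cap A_v|}{a_ua_w}.$$
We split this sum according to the value of $\mathbf B(u,w)$.

* If $\mathbf B(u,w)=0$, which includes the case $u=w$, the fraction is at most $1/s$. The weights $y_uy_w$ of these pairs total $\rho^2-\rho\sum_uy_u^2$.
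* If $\mathbf B(u,w)=1$, the fraction is at most $P_uP_w\phi_{uw}$. The unordered pairs with $\phi_{uw}=1$ are disjoint subsets of $U$, so $\sum'y_uy_w\phi_{uw}\le z$. These terms therefore total at most $z+\mathcal R$.

Cauchy–Schwarz gives $(\sum_cF_c)^2\le xs\sum_cF_c^2$. Substituting the bounds above and using $2\rho/x=5.4s$, we get
$$\Psi:=\frac{(\rho-t)^2}x+(\rho-s)z+\rho\sum_{u\notin U}y_u^2-\rho^2\le7s\mathcal R.\tag{11}$$

**Step 3: $\Psi\ge0.09s^2$.** Note that $\rho-k=(0.7x+2)s>0$. Define
$$\theta=\frac{\rho-k}{6s-k}\in(0,1],\qquad\Gamma=\frac{\rho-k}x+\rho\theta,\qquad\Phi=\Gamma(\rho-k)+(\rho-s)k-\rho^2.$$
Direct expansion gives
$$\frac\Phi{s^2}=\Big(\frac1x+\frac{2.7x}{8-2x}\Big)(0.7x+2)^2+(2.7x-1)(2x-2)-(2.7x)^2=\frac{p(x)}{x(4-x)},$$
where
$$p(x)=2.5515x^4+3.13x^3-27.04x^2+15.2x+16 .$$
With $h=x-1.7\ge-0.7$, we have exactly
$$p(x)=0.38247315+0.543178h+33.16601h^2+20.4802h^3+2.5515h^4.$$
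So $p(x)\ge0.38-0.55|h|+18h^2>0.37$. Since $0<x(4-x)\le4$, it follows that $\Phi\ge0.09s^2$.

In particular, $\Gamma(\rho-k)>\rho^2-(\rho-s)k\ge(\rho-s)(\rho-k)$. Hence $\Gamma>\rho-s$.

To compare $\Psi$ with $\Phi$, we use three tangent-line bounds:
$$(\rho-t)^2\ge(\rho-k)^2+2(\rho-k)(k-t),$$
$$z\ge2t-|U|,\qquad\sum_{u\notin U}y_u^2\ge2\theta(\rho-t)-\theta^2(6s-|U|).$$
Substituting them in (11) gives
$$\Psi-\Phi\ge2(k-t)(\Gamma-\rho+s)+(k-|U|)(\rho-s-\rho\theta^2).$$
We have $\rho\theta^2\le\Gamma$, and $0\le k-|U|\le k-t$ by (10). So the right side is at least $(k-t)(\Gamma-\rho+s)\ge0$.

Thus $\Psi\ge0.09s^2$, and (11) gives $\mathcal R\ge s/80$. This implies (9) for large $\Delta$. ∎

**Proof of Theorem 2, and of Theorem 3(1) for $\delta\ge1/6$.** Take $s=\Delta/6$, so that $K=6$, and use the thresholds of Lemma 10. For large $\Delta$,
$$\frac1{b_v-1}\le\frac7\Delta,\qquad\frac{\rho_v}{b_v-1}\le\frac{2.7s}{s-1}\le2.71<e.$$
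Theorem 4, with $\Lambda=7$ and $r^2=2.71/e$, gives (H) with an absolute constant $\gamma>0$. Proposition 6 gives $\zeta\ge\gamma-O(\Delta^{-1/2})\ge\gamma/2$ for large $\Delta$. ∎

## 6. Spectral independence and optimal mixing

We prove Theorem 3(2) by the standard passage from a spectral gap to spectral independence [AJKPV].

Pin any set of vertices to a proper partial $q$-coloring. The remaining vertices form a list-coloring instance covered by Theorem 3(1). Its influence matrix, as defined in [CGŠV], is
$$\mathcal M((v,i),(w,j))=\Pr(\sigma_w=j\mid\sigma_v=i)-\Pr(\sigma_w=j)\quad\text{for }v\ne w,$$
with zero entries for $v=w$. Being $\eta$-spectrally independent means that the eigenvalues of $\mathcal M$, which are real, are at most $\eta$ under every pinning.

Let $(f_v(i))$ be a right eigenvector of $\mathcal M$ with eigenvalue $\vartheta>0$. The eigenvalue equation shows that each $f_v(\sigma_v)$ has mean zero. It also shows that $f=\sum_vf_v(\sigma_v)$ satisfies
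$$\operatorname{Var}f=(1+\vartheta)\sum_v\operatorname{Var}f_v(\sigma_v).$$
Theorem 3(1) gives
$$\kappa(\delta)\operatorname{Var}f\le\sum_v\|D_vf\|^2\le\sum_v\operatorname{Var}f_v(\sigma_v).$$
Hence $\vartheta\le1/\kappa(\delta)$.

The main theorem of [CLV] says that the Glauber dynamics of a spin system on a graph of maximum degree $\Delta$ mixes in time $O_{\Delta,b,\eta}(n\log n)$ under three conditions:

* the distribution is $\eta$-spectrally independent;
* the dynamics is irreducible under every pinning;
* every nonzero single-vertex marginal, under every pinning, is at least $b$.

We have proved the first condition. The second holds because $q\ge\Delta+2$. For the third, any coloring extending the pinning can be changed, at unpinned vertices of $N[v]$ only, to give $v$ any prescribed feasible color. So we may take $b=q^{-\Delta-1}$. This proves Theorem 3(2). ∎
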